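\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}

\title[Undecidability beyond the metastable range]{On the undecidability of embedding problems beyond the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\ET}{\operatorname{T}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
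\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We consider the problem of deciding whether a smooth $m$-manifold embeds in $\R^n$. In the metastable range $2n\ge 3m+3$ this can be done by an algorithm. We prove that for closed manifolds there is no algorithm when $m\ge 33$, the codimension is odd and at least three, and $2n\le 3m-4$. For manifolds with boundary we prove the same in even codimension when $2n\le 3m-2$. Thus the metastable range is, up to three values of $n$, the range in which the embedding problem is solvable. We also show that embeddability of simplicial complexes in $\R^d$, $d\ge 7$, is at least as hard as Hilbert's tenth problem over $\Q$ in every dimension outside the metastable range.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
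Let $M$ be a compact smooth manifold of dimension $m$, and let $\Emb(M,\R^n)$ be the space of smooth embeddings of $M$ into $\R^n$. One aim of manifold calculus is to reduce questions about such spaces to finite computations. Arone and Turchin~\cite{AT} achieved this for the rational homology of long embeddings of $\R^m$ into $\R^n$ modulo immersions, when $2m+1<n$. Their answer is a sum of explicit finite complexes, and they gave a related model for open subsets of $\R^m$. Fresse, Turchin and Willwacher~\cite{FTW} later obtained graph complex models in all codimensions $n-m\ge 3$. There the path components are governed by a Maurer--Cartan equation.

These results raise the question whether the homology of $\Emb(M,\R^n)$ can be computed whenever $n-m\ge 3$. We show that it cannot, and that the difficulty occurs already in degree zero. Asking whether $\HH_0(\Emb(M,\R^n))$ vanishes is Whitney's problem of whether $M$ embeds in $\R^n$.

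In the \emph{metastable range} $2n\ge 3m+3$, Haefliger~\cite{HaefligerStable} reduced this problem to the existence of an equivariant map from the deleted product of $M$ to $S^{n-1}$. \v{C}adek, Kr\v{c}\'al and Vok\v{r}\'inek~\cite{CKV} gave an algorithm that decides whether such a map exists. Our first main result says that this range is essentially the largest possible (it is proved in Section~\ref{section: closed}).

\begin{theorem}\label{theorem: first main}
Suppose that $m\ge 33$, that $n-m\ge 3$ is odd, and that $2n\le 3m-4$. There is no algorithm that decides whether a closed connected oriented smooth $m$-manifold embeds smoothly in $\R^n$.
\end{theorem}

In even codimension we have to allow a boundary. The following is proved in Section~\ref{section: even}.

\begin{theorem}\label{theorem: even}
Suppose that $n-m\ge 2$ is even and that $2n\le 3m-2$. There is no algorithm that decides whether a compact smooth $m$-manifold with boundary embeds smoothly in $\R^n$. The same holds for immersions.
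\end{theorem}

\begin{remark}
The closest earlier work is that of Manin and Weinberger~\cite{MW}. They proved that embeddability of manifolds with boundary is undecidable when $n-m$ is even and $11m\ge 10n+1$. They obtained Diophantine equations from the identity $e^2=p_{q/2}$ for a normal bundle of even rank $q$, and Theorem~\ref{theorem: even} uses their idea. It does not apply to Theorem~\ref{theorem: first main}, for two reasons. The normal Euler class of a closed embedded manifold vanishes, and, as they showed, immersibility is decidable in odd codimension.
\end{remark}

The proof of Theorem~\ref{theorem: first main} uses linking numbers instead. It is not hard to build manifolds whose embeddings yield linking numbers that satisfy prescribed quadratic equations. These equations are homogeneous, so they only detect rational solutions. To detect integer solutions we need a linking number that is forced to be both non-zero and bounded. We get it from a two-component link whose self-linking classes, in the sense of Bo\'echat and Haefliger~\cite{BH}, span a definite lattice of type $A_2$. The length of the relevant vector in this lattice is fixed by a Pontryagin number.

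The theorem has the following consequence for the Taylor tower.

\begin{corollary}
Under the hypotheses of Theorem~\ref{theorem: first main}, no algorithm computes $\HH_0(\Emb(M,\R^n);\Q)$. If moreover $3n\ge 4m+5$, no algorithm decides whether the third Taylor approximation $\ET_3\Emb(M,\R^n)$ is empty.
\end{corollary}
\begin{proof}
The first statement is immediate. By the convergence theorem of Goodwillie, Klein and Weiss~\cite{GK,GW}, the map $\Emb(M,\R^n)\to \ET_k\Emb(M,\R^n)$ is $(k(n-m-2)+1-m)$-connected. For $k=3$ this number is $3n-4m-5\ge 0$, so the source is empty if and only if the target is.
\end{proof}

There is a companion result for simplicial complexes (Section~\ref{section: complexes}). PL embeddability of $k$-complexes in $\R^d$ is decidable if $2d\ge 3k+3$ \cite{Weber,CKV}. It is undecidable if $d\ge 5$ and $k\ge d-1$ \cite{MTW}. Hilbert's tenth problem over $\Q$ asks for an algorithm that decides whether a polynomial with integer coefficients has a rational root.

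\begin{theorem}\label{theorem: complexes}
Suppose that $d\ge 7$ and $2d\le 3k+2$. An algorithm that decides whether a finite simplicial complex of dimension at most $k$ embeds piecewise linearly in $\R^d$ would solve Hilbert's tenth problem over $\Q$.
\end{theorem}

\begin{remark}
Filakovsk\'y, Wagner and Zhechev~\cite{FWZ} announced that this problem is undecidable outside the metastable range, building on~\cite{CKMVW}. Skopenkov~\cite{Skopenkov} pointed out a gap: the argument needs a linking number to be $\pm1$, and it is only known to be odd (see also~\cite{KS}). Our proof follows their scheme, and shows what can be concluded from oddness alone.
\end{remark}

\begin{remark}
Several cases remain open. We do not treat closed manifolds in even codimension, the dimensions $3m-3\le 2n\le 3m+2$, or finitely many small pairs $(m,n)$ of odd codimension. Theorem~\ref{theorem: complexes} is a reduction, and it gives undecidability only in combination with a negative solution of Hilbert's tenth problem over $\Q$. Theorems~\ref{theorem: first main} and~\ref{theorem: even} are unconditional.
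\end{remark}

\subsubsection*{Outline of the sections} In Section~\ref{section: systems} we put Diophantine equations into a convenient form. Section~\ref{section: handles} contains two lemmas on attaching handles inside a sphere. In Section~\ref{section: block} we introduce a manifold that encodes multiplication, and associate a finite list of manifolds with a system of equations. Section~\ref{section: even} deals with even codimension. In Section~\ref{section: link} we prove a quadratic relation for embeddings of odd codimension and construct the $A_2$ link. We apply these to manifolds with boundary in Section~\ref{section: odd}, and pass to closed manifolds in Section~\ref{section: closed}. Section~\ref{section: complexes} is about simplicial complexes.

Manifolds and vector bundles are oriented. Unless coefficients are shown, homology is integral and cohomology is rational. We do not distinguish between embeddings in $\R^n$ and in $S^n$.

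\section{Diophantine systems}\label{section: systems}
We use the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Matiyasevich}: no algorithm decides whether a polynomial with integer coefficients has an integer root.

\begin{definition}
A \emph{system} $\calS$ consists of $3N$ unknowns $x_s,y_s,z_s$, the $N$ equations $x_sy_s=z_s$, and finitely many inhomogeneous linear equations with integer coefficients.
\end{definition}

\begin{lemma}\label{lemma: systems}
Let $P$ be a polynomial with integer coefficients.
\begin{enumerate}
\item Given $D\ge 1$, one can compute a system that has an integer solution if $P$ has an integer root, and has no solution in $\frac1D\Z$ otherwise.
\item One can compute a system that has an integer solution if $P$ has a rational root, and has no rational solution otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Polynomial equations are turned into a system by introducing an unknown for each intermediate product, and making copies of unknowns by means of linear equations. For (1), apply this to $P=0$, and include an unknown for $t^D$ for each variable $t$ of $P$. If $t$ is rational but not an integer, then the denominator of $t^D$ is at least $2^D>D$. For (2), homogenize $P$ with a new variable $t_0$ and add the equation $t_0=1+a^2+b^2+c^2+d^2$. Every positive integer has this form, and every rational number of this form is non-zero.
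\end{proof}

\begin{definition}\label{def: relations}
Suppose that we are given elements $g$ and $\alpha_s,\beta_s,\gamma_s,\delta_s$, $1\le s\le N$, of an abelian group. The \emph{relations of $\calS$} are the elements $\delta_s-g$, together with the elements obtained from the linear equations by substituting $\alpha_s,\beta_s,\gamma_s,g$ for $x_s,y_s,z_s,1$.
\end{definition}
Let $v$ be a homomorphism to $\Q$ that vanishes on the relations and satisfies
\begin{equation}\label{eq: product}
v(g)\ne 0,\qquad v(\alpha_s)v(\beta_s)=v(\gamma_s)v(\delta_s)\quad\text{for all } s.
\end{equation}
Then $(x_s,y_s,z_s)=(v(\alpha_s),v(\beta_s),v(\gamma_s))/v(g)$ is a solution of $\calS$.

\begin{remark}\label{remark: input}
A manifold is given to an algorithm as a compact semialgebraic $C^1$ submanifold of a Euclidean space, defined over the real algebraic numbers. Every compact smooth manifold has such a model, and $C^1$ embeddability is equivalent to smooth embeddability.

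Our constructions start from finitely many manifolds, bundles and maps that depend only on $m$ and $n$. These are built into the reduction and need not be computed. The remaining steps are gluing, general position, pulling back bundles, and transversality. By approximation their results can be chosen semialgebraic, together with the maps and homotopies that witness their defining properties. The correctness of a candidate is then a first order statement about real numbers. So the results can be found by exhaustive search, using Tarski's algorithm.
\end{remark}

\section{Handles and surgery inside a sphere}\label{section: handles}
The two lemmas of this section are standard; compare~\cite{HaefligerKnots}. We use the fact that the Stiefel manifold of $a$-frames in $\R^b$ is $(b-a-1)$-connected.

\begin{lemma}\label{lemma: handles}
Let $M_0\subset S^n$ be a compact $m$-manifold of codimension $q\ge 1$, and suppose that $m\ge 2l+2$, where $l\ge 2$. Let $\sigma_1,\dots,\sigma_k$ be disjoint embedded $l$-spheres in $\partial M_0$. Suppose that each $\sigma_i$, pushed outward from $M_0$, is null-homotopic in $S^n\setminus M_0$, and that the normal bundle of $M_0$ is trivialized over each $\sigma_i$.

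Then the $\sigma_i$ have framings in $\partial M_0$ such that the embedding extends to the manifold $M$ obtained by attaching $(l+1)$-handles along them. The normal bundle of $M$ is obtained from that of $M_0$ by extending the given trivializations over the handles.
\end{lemma}
\begin{proof}
Since $2(l+1)<n$, the null-homotopies can be chosen to be disjoint embedded disks, which leave $M_0$ in the outward direction and otherwise avoid it. The normal bundle of such a disk is trivial of rank $n-l-1$. Over the boundary it contains the given $q$-frame. The relevant Stiefel manifold is $(m-l-2)$-connected and $m-l-2\ge l$, so the frame extends over the disk. A small disk bundle in its orthogonal complement is the required handle.
\end{proof}

\begin{lemma}\label{lemma: surgery}
Let $l\ge 2$, and let $\eta$ be a vector bundle of rank $n-2l\ge l+1$ over a simply connected finite complex $Z$. Let $Y_k\subset S^n$ be finitely many disjoint non-empty closed $2l$-manifolds, with normal bundles pulled back from $\eta$. Then there are disjoint cobordisms in $S^n\times[0,1]$, with normal bundles pulled back from $\eta$, from the $Y_k$ to manifolds whose maps to $Z$ are $l$-connected.
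\end{lemma}
\begin{proof}
Each map can be made $l$-connected by finitely many surgeries on embedded spheres $S^i\subset Y_k$, $i<l$, that come with null-homotopies in $Z$. We must perform such a surgery inside $S^n$. The null-homotopy trivializes the normal bundle of $Y_k$ over $S^i$. Since $i+1+2l<n$, general position gives an embedded disk $D^{i+1}$ that leaves $S^i$ along the first vector of the trivialization and otherwise avoids all the $Y_k$. The other $n-2l-1$ vectors extend to a normal frame over the disk, because the relevant Stiefel manifold is $(2l-i-1)$-connected. The orthogonal complement gives a handle $D^{i+1}\times D^{2l-i}$. The trace of the surgery along this handle embeds in $S^n\times[0,1]$, and the bundle map extends over it.
\end{proof}

\section{The multiplication block}\label{section: block}
For even $l\ge 2$, let $X=(S^l\times S^l)\#(S^l\times S^l)$. Let $\alpha,\beta\in \HH_l(X)$ be the factors of the first summand and $\gamma,\delta$ those of the second. Orient them so that
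\begin{equation}\label{eq: square}
v^2[X]=2\big(v(\alpha)v(\beta)-v(\gamma)v(\delta)\big)\qquad\text{for } v\in\HH^l(X).
\end{equation}
By a \emph{handlebody} we mean a boundary connected sum of copies of $S^l\times D^{l+1}$.

\begin{lemma}\label{lemma: block}
\begin{enumerate}
\item Let $l$ be even, and let $v\in\HH^l(X;\Z)$ satisfy $v^2=0$. There is a diffeomorphism from $X$ to the boundary of a handlebody $V$ such that $v$ extends to $\HH^l(V;\Z)$.
\item Let $l$ be odd and $t\in\Z$. The same conclusion holds for $S^l\times S^l$ and the class that takes the values $1$ and $2t$ on the two factors.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Identify $v$ with the matrix $\left(\begin{smallmatrix} v(\alpha)&v(\gamma)\\ v(\delta)&v(\beta)\end{smallmatrix}\right)$, which has determinant zero. Left multiplication by $\mathrm{SL}_2(\Z)$ preserves the form~\eqref{eq: square}, and can be used to make the second row vanish. Every isometry of the intersection form of $X$ is induced by a diffeomorphism (\cite{Wall} for $l=2$, \cite{Kreck} for $l>2$). So we may assume that $v(\beta)=v(\delta)=0$. Then $v$ extends over the standard handlebody in which $\beta$ and $\delta$ bound disks.

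(2) Let $A\colon S^l\to \SO(l+1)$ be the clutching function of $TS^{l+1}$. The map $y\mapsto A(y)x_0$ has degree $\pm2$. So one of the diffeomorphisms $(x,y)\mapsto (A(y)^{\pm t}x,y)$ pulls the class of the first projection back to the given class.
\end{proof}

We now describe the manifolds used in the smooth theorems. Let $l$ be even and $c\ge 2$. A \emph{reference piece} consists of the following data:
\begin{itemize}
\item a $D^c$-bundle $R$ over a closed $2l$-manifold $Y$;
\item a subgroup $\calK\subset\HH_l(Y)$ and an element $g\in\HH_l(Y)$;
\item maps $S^l\to\partial R$ that represent generators of $\HH_l(R)=\HH_l(Y)$, and over which $TR$ is stably trivial.
\end{itemize}

\begin{definition}\label{def: list}
Fix a reference piece, and let $\calS$ be a system. Let $M_0$ be the boundary connected sum of the components of $R$ and of $N$ blocks $X_s\times D^c$, where $X_s$ is a copy of $X$. Consider the relations of $\calS$ in $\HH_l(M_0)$, together with a finite set of generators of $\calK$. Represent each of these classes by a sum, formed along arcs, of the given spheres in $\partial R$ and of standard spheres in $X_s\times\partial D^c$. Since $\dim\partial M_0\ge 2l+1$, we may take the results to be disjoint embedded spheres $\sigma_i\subset\partial M_0$.

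Let $\calM(\calS)$ be the list of manifolds obtained from $M_0$ by attaching $(l+1)$-handles along all the $\sigma_i$, with all possible framings.
\end{definition}
The normal bundle of $\sigma_i$ in $\partial M_0$ is stably trivial and has rank $l+c-1>l$, so it is trivial. Its framings form a torsor over $\pi_l\SO(l+c-1)$, which is finite because $l$ is even. Thus $\calM(\calS)$ is a finite list, and it can be computed from $\calS$ by Remark~\ref{remark: input}.

Each $M$ in the list is a connected manifold of dimension $2l+c$ that contains $Y$ and the $X_s$. Every class in $\HH^l(M)$ vanishes on $\calK$ and on the relations of $\calS$.

The manifold $M_0$ is a regular neighborhood of the union of $Y$, the $X_s$ and some arcs. So for any embedding $M_0\subset S^n$, general position shows that $S^n\setminus M_0$ is $(n-2l-2)$-connected. If $n=3l+1$, then the Hurewicz theorem and Alexander duality show that an element of $\pi_l(S^n\setminus M_0)$ is determined by its linking numbers with the components of $Y$ and with the $X_s$.

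Both of our reference pieces involve the following bundle.

\begin{lemma}\label{lemma: bundle}
For every even $c\ge 2$ there is a bundle $\xi_c$ of rank $c$ over $S^c\times S^c$ such that $e(\xi_c)^2\ne 0$, and such that its pullback along any map from $S^c$ is a multiple of $TS^c$ in $\pi_c\BSO(c)$.
\end{lemma}
\begin{proof}
Let $\tau\in\pi_c\BSO(c)$ be the class of $TS^c$. The group $\pi_{2c-1}\BSO(c)$ is finite, so the Whitehead product $[k\tau,k\tau]$ vanishes for some $k>0$. Then $k\tau\vee k\tau$ extends over $S^c\times S^c$. The square of its Euler class is $8k^2$ times a generator.
\end{proof}

\section{Even codimension}\label{section: even}
Let $q\ge 2$ be even, and take $l=q$ and $c=2$. The double suspension of the Thom space of $\xi_q$ is rationally a wedge of spheres. So some map from $S^{3q+2}$ to it is non-zero on the top homology group. By transversality we obtain a closed manifold $Y^{2q}\subset S^{3q+2}$ with normal bundle $f^*\xi_q\oplus\R^2$, where $f\colon Y\to S^q\times S^q$ has non-zero degree. By Lemma~\ref{lemma: surgery} we may assume that $Y$ is $(q-1)$-connected.

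Let $e=f^*e(\xi_q)$, so that $e^2[Y]\neq 0$. As the reference piece we take $R=Y\times D^2$, the subgroup $\calK=\ker e$, any $g$ with $e(g)\ne0$, and any spheres in $Y\times\{\mathrm{pt}\}\subset\partial R$ that generate $\HH_q(Y)$. The normal bundle of $R$ restricts to a multiple of $TS^q$ on each of these spheres. In particular $TR$ is stably trivial over them, and $D=|e(g)|$ is even.

\begin{proposition}\label{prop: even}
Let $\calS$ be a system.
\begin{enumerate}
\item If $\calS$ has an integer solution, then some $M\in\calM(\calS)$ embeds in $S^{3q+2}$.
\item If $M\times D^j$ immerses in $\R^{3q+2+j}$ for some $M\in\calM(\calS)$ and $j\ge 0$, then $\calS$ has a solution in $\frac1D\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $v_s\in\HH^q(X_s;\Z)$ take the values $x_s,y_s,z_s,1$ on $\alpha_s,\beta_s,\gamma_s,\delta_s$. Then $v_s^2=0$. By Lemma~\ref{lemma: block}, we may write $X_s=\partial V_s$ so that $v_s$ extends over $V_s$.

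For every integer $k$, the manifold $S^q\times D^{q+2}$ embeds in $\R^{3q+2}$ with normal bundle $k\cdot TS^q$. Indeed, the sum of this bundle with a trivial bundle of rank $q+2$ is trivial, so it is the normal bundle of the standard $q$-sphere. Since $e(g)$ is even, it follows that $V_s\times D^1$ embeds with normal Euler class $e(g)v_s$, and with a normal bundle that is a multiple of $TS^q$ on each core sphere.

A collar of $X_s$ in $V_s$ gives $X_s\times D^2\subset V_s\times D^1$. Place these blocks and $R$ in disjoint balls, and join them by $1$-handles. This embeds $M_0$ in $S^{3q+2}$. Over each $\sigma_i$ the normal bundle is a multiple of $TS^q$. Its Euler number is zero, because we started from a solution of $\calS$. Hence it is trivial. The complement of $M_0$ is $q$-connected, so Lemma~\ref{lemma: handles} applies.

(2) Let $v\in\HH^q(M;\Z)$ be the Euler class of the normal bundle $\nu$ of the immersion. Then $v^2=p_{q/2}(\nu)$, and rationally this class is determined by $TM$. Therefore $v^2[X_s]=0$ and $v^2[Y]=e^2[Y]$. Since $v$ vanishes on $\ker e$, its restriction to $Y$ is a rational multiple of $e$. That multiple must be $\pm e$. So $v$ satisfies~\eqref{eq: product} with $v(g)=\pm D$.
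\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: even}]
Put $q=n-m$ and $j=m-2q-2\ge 0$. Given a polynomial $P$, form the system $\calS$ of Lemma~\ref{lemma: systems}(1). By Proposition~\ref{prop: even}, $P$ has an integer root if and only if one of the manifolds $M\times D^j$, $M\in\calM(\calS)$, embeds in $\R^n$. The same holds with ``immerses'' in place of ``embeds''.
\end{proof}

\section{Self-linking classes and the $A_2$ link}\label{section: link}
Let $\eta$ be a vector bundle of odd rank $l+1\ge 3$. Let $\eps_\eta\in\HH^l(S(\eta))$ be the Euler class of the tangent bundle along the fibers of its sphere bundle. The fiber integral of $\eps_\eta$ is $2$, and $\eps_\eta^2=p_{l/2}(\eta)$. Every rational cohomology class of $S(\eta)$ can be written uniquely as $b+\eps_\eta z$, where $b$ and $z$ come from the base.

Now let $W\subset S^n$ be a closed submanifold with normal bundle $\eta$. Let $u\in\HH^l(S^n\setminus W;\Z)$ be the class given by linking number with $W$. Its fiber integral over $S(\eta)$ is $1$, so
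\begin{equation}\label{eq: self-linking}
u|_{S(\eta)}=a+\tfrac12\eps_\eta
\end{equation}
for a unique class $a\in\HH^l(W)$. For $4$-manifolds in $S^7$, the class $2a$ is the invariant of~\cite{BH}.

\begin{proposition}\label{prop: relation}
Let $r$ and $c$ be positive even integers, let $l=r+c$, and let $n>2l+1$. Let $M\subset S^n$ be a compact submanifold with normal bundle $\nu$ of rank $r+1$. Let $W$ be a closed submanifold of the interior of $M$, with normal bundle $\xi$ of rank $c$. There are classes $b\in\HH^l(M)$ and $z\in\HH^c(M)$ with the following properties.
\begin{enumerate}
\item The class $2b$ is integral, and $z$ restricts to $\pm\frac12e(\xi)$ on each component of $W$.
\item If the image of $b|_W\cap[W]$ in $\HH_*(M;\Q)$ is zero, then $b^2+p_{r/2}(\nu)z^2=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The sphere bundle $S(\nu)$ maps to $S^n\setminus M\subset S^n\setminus W$. Define $b$ and $z$ by $u|_{S(\nu)}=b+\eps_\nu z$. The fiber integral of $\eps_\nu u$ is $2b$, so this class is integral.

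The normal bundle of $W$ in $S^n$ is $\eta=\xi\oplus\nu$. On the subbundle $S(\nu)|_W\subset S(\eta)$, the class $\eps_\eta$ restricts to $\pm e(\xi)\eps_\nu$. Comparison with~\eqref{eq: self-linking} gives $z|_W=\pm\frac12e(\xi)$ and $b|_W=a$.

Up to sign, the Alexander duality isomorphism $\HH^{2l}(S^n\setminus W)\cong\HH_{n-2l-1}(W;\Q)$ is fiber integration over $S(\eta)$ followed by Poincar\'e duality. By~\eqref{eq: self-linking}, it takes $u^2$ to $\pm2a\cap[W]$. Alexander duality is natural for the inclusion $W\subset M$. So under the hypothesis of (2), $u^2$ vanishes on $S^n\setminus M$. Therefore $(b+\eps_\nu z)^2=0$. The component of this equation that comes from the base is $b^2+p_{r/2}(\nu)z^2=0$.
\end{proof}

We need the following elementary fact from rational homotopy theory.

\begin{lemma}\label{lemma: odd}
Let $T$ be a simply connected space of finite type whose reduced rational homology lies in odd degrees. Then the rational Hurewicz map of $T$ is surjective, and the even homotopy groups of $T$ are finite.
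\end{lemma}
\begin{proof}
Rationally, $T$ has a cell structure with only odd-dimensional cells besides the basepoint. The rational homotopy of a wedge of odd spheres lies in odd degrees. By induction all the attaching maps are trivial, so $T$ is rationally a wedge of odd spheres.
\end{proof}

From now until the end of Section~\ref{section: closed}, fix positive even integers $r\neq c$, and put $q=r+1$ and $l=r+c$.

Lemma~\ref{lemma: odd} applies to the Thom space $\MSO(q)$, so $\pi_{2r}\MSO(q)$ is finite. On the other hand, $p_{r/2}$ is non-zero on $\pi_{2r}\BSO(q)$. By passing to a multiple, we can choose a bundle $\nu$ of rank $q$ over $S^{2r}$ such that
\begin{equation}\label{eq: nu}
p_{r/2}(\nu)\ne0,\qquad\text{and}\qquad S^{2r}\xrightarrow{\ \nu\ }\BSO(q)\longrightarrow\MSO(q)\ \text{ is null-homotopic}.
\end{equation}
Here the second map is the zero section. Let
\[
Z=S^c\times S^c\times S^{2r},\qquad \eta=\xi_c\oplus\nu,\qquad p=p_{l/2}(\eta)=e(\xi_c)^2\,p_{r/2}(\nu).
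\]
Then $\eta$ has rank $l+1$ and $p\neq0$. Since $r\neq c$, we have $\HH_l(Z)=0$.

Suppose that $Y=Y_0\sqcup Y_1\subset S^{3l+1}$ is a closed $2l$-manifold. Let $u_i$ be the linking class of $Y_i$. Define $\lambda_i\in\HH^l(Y)$ by requiring that $u_i$ restrict to $\lambda_i+\frac12\eps$ on the normal sphere bundle of $Y_i$, and to $\lambda_i$ on that of $Y_{1-i}$.

\begin{proposition}\label{prop: link}
There is a link $Y=Y_0\sqcup Y_1\subset S^{3l+1}$ whose normal bundle is pulled back from $\eta$ along $l$-connected maps $Y_k\to Z$, and a rational number $\kappa>0$, such that
\[
\big(\lambda_i\lambda_j[Y_0]\big)_{i,j}=-\big(\lambda_i\lambda_j[Y_1]\big)_{i,j}=\kappa\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad p[Y_0]=-24\kappa .
\]
\end{proposition}
\begin{proof}
Let $K=K(\Z,l)\times K(\Z,l)$, so that $\HH^*(K)=\Q[w_0,w_1]$. Form a space $T$ by attaching two copies of $D(\eta)\times K$ to $K$. The attaching maps $S(\eta)\times K\to K$ are given by the pairs of classes $(w_0+\eps_\eta,w_1)$ and $(w_0,w_1+\eps_\eta)$. The space $T$ is simply connected.

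By the Thom isomorphism, $\HH^*(T,K)$ is the sum of two copies of $\HH^{*-l-1}(Z\times K)$. In particular it lies in odd degrees. The coboundary map takes a polynomial $G(w_0,w_1)$ to the pair of fiber integrals of $G(w_0+\eps_\eta,w_1)$ and $G(w_0,w_1+\eps_\eta)$. Over a point of $Z$ these are twice the partial derivatives of $G$. So the coboundary map is injective in positive degrees, and the reduced cohomology of $T$ is a quotient of $\HH^*(T,K)$. By Lemma~\ref{lemma: odd}, the rational Hurewicz map of $T$ is surjective.

Choose $\mu\in\HH_{2l}(Z\times K;\Q)$ with
\[
\mu(w_0^2)=\mu(w_1^2)=2,\qquad\mu(w_0w_1)=1,\qquad\mu(p)=-6 .
\]
Consider $(\mu,-\mu)$ as an element of $\HH_{3l+1}(T,K;\Q)$. The values of its boundary on $w_0^3$, $w_0^2w_1$, $w_0w_1^2$ and $w_1^3$ are, up to a common factor,
\[
\mu(3w_0^2+p),\qquad\mu(2w_0w_1-w_0^2),\qquad\mu(w_1^2-2w_0w_1),\qquad-\mu(3w_1^2+p).
\]
All four vanish. Hence a positive multiple $(4\kappa\mu,-4\kappa\mu)$ is the image of the fundamental class under a map $S^{3l+1}\to T$.

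Make this map transverse to the two zero sections, and let $Y_0$ and $Y_1$ be their preimages. They represent $4\kappa\mu$ and $-4\kappa\mu$ in $Z\times K$. The complement of a tubular neighborhood of $Y$ maps to $K$. The pullback of $w_i$ to it has value $2$ on the meridians of $Y_i$, and $0$ on those of $Y_{1-i}$. So this pullback equals $2u_i$. From the attaching maps we see that $w_i$ pulls back to $2\lambda_i$ on $Y$. This gives the stated numbers.

Finally, apply Lemma~\ref{lemma: surgery} to make the maps $Y_k\to Z$ $l$-connected. The linking classes $u_i$ extend over the complement of the cobordisms, and hence the $\lambda_i$ extend over the cobordisms. So the numbers do not change.
\end{proof}

\section{Odd codimension}\label{section: odd}
We use the link of Proposition~\ref{prop: link} to define a reference piece. Let $R\subset S^{3l+1}$ be the disk bundle of $\xi_c$ over $Y$. Its normal bundle is pulled back from $\nu$. Let
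\[
\lambda=(\lambda_0,\lambda_1)\colon\HH_l(Y_0)\oplus\HH_l(Y_1)\longrightarrow\Q^2,\qquad\calK=\ker\lambda .
\]
The maps $Y_k\to Z$ are $l$-connected and $\HH_l(Z)=0$. By the relative Hurewicz theorem, $\HH_l(Y_k)$ is generated by spheres that are null-homotopic in $Z$. Over such a sphere $\xi_c$ and $\nu$ are trivial. So it lifts to $\partial R$, and $TR$ is stably trivial over it. We use these lifts as the chosen spheres.

The class $\eps_\eta$ vanishes on $S(\xi_c)\subset S(\eta)$, since the vertical tangent bundle there has the summand $\nu$ of odd rank. Consequently, the linking numbers of a sphere in $\partial R$ with $Y_0$ and $Y_1$ are given by $\lambda$.

It remains to choose $g$. Let $B$ be the set of classes $b\in\HH^l(Y_0)$ such that $b$ is a rational combination of $\lambda_0$ and $\lambda_1$, the class $2b$ is integral, and $b^2[Y_0]=6\kappa$. The intersection form is positive definite on the span of $\lambda_0$ and $\lambda_1$. So $B$ is finite, and it does not contain zero. Choose $g\in\HH_l(Y_0)$ such that $b(g)\ne0$ for all $b\in B$. Let $D$ be the product of the integers $|2b(g)|$, $b\in B$.

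Let $h_0\colon M_0\to S^{2r}$ be a map that is the projection on $R$ and is constant on the blocks. It is null-homotopic on each $\sigma_i$, and we fix null-homotopies. For each $M\in\calM(\calS)$, they give an extension $h\colon M\to S^{2r}$.

In what follows, $M\times S^j$ is to be read as $M$ when $j=0$.

\begin{proposition}\label{prop: odd}
Let $\calS$ be a system.
\begin{enumerate}
\item If $\calS$ has an integer solution, then some $M\in\calM(\calS)$ embeds in $S^{3l+1}$ with normal bundle isomorphic to $h^*\nu$.
\item Let $j\ge0$, and suppose that $l-j\notin\{0,c,2c,2r\}$. If $M\times S^j$ embeds in $S^{3l+1+j}$ for some $M\in\calM(\calS)$, then $\calS$ has a solution in $\frac1D\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Define $v_s$ and $V_s$ from the solution as in the proof of Proposition~\ref{prop: even}. The complement of $R$ is $(l-1)$-connected, and linking numbers identify its $l$-th homotopy group with $\Z^2$. By general position we can embed the cores of the $V_s$ disjointly in this complement, in such a way that a class $\theta\in\HH_l(V_s)$ has linking numbers $v_s(\theta)\lambda(g)$ with $(Y_0,Y_1)$.

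An embedded $l$-sphere in $S^{3l+1}$ has trivial normal bundle. So the cores thicken to disjoint copies of $V_s\times D^c$ with trivial normal bundles. These contain the blocks $X_s\times D^c$. Join the blocks and $R$ by $1$-handles that otherwise avoid the $V_s\times D^c$. This embeds $M_0$ with normal bundle $h_0^*\nu$.

Each $\sigma_i$ has linking number zero with $Y_0$ and $Y_1$. For the generators of $\calK$ this holds by definition, and for the relations it holds because we started from a solution. Moreover, $\partial M_0$ is disjoint from the manifold $V_s\times\{0\}$, whose boundary is $X_s$. So $\sigma_i$ has linking number zero with each $X_s$. It follows that $\sigma_i$, pushed outward, is null-homotopic in $S^{3l+1}\setminus M_0$.

The fixed null-homotopies of $h_0$ trivialize the normal bundle over the $\sigma_i$. Now Lemma~\ref{lemma: handles} gives the result.

(2) Apply Proposition~\ref{prop: relation} to the submanifold $W=Y\times S^j$ of $M\times S^j$. Let $b$ and $z$ be the resulting classes, and let $v$ be the restriction of $b$ to $M\times\{\mathrm{pt}\}$. Since $v$ vanishes on $\calK$, there are rational numbers $t_0,t_1$ such that
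\[
v|_Y=t_0\lambda_0+t_1\lambda_1 .
\]
The intersection matrices of $Y_0$ and $Y_1$ in Proposition~\ref{prop: link} are opposite. Hence for $i=0,1$,
\[
\lambda_i\big(v|_Y\cap[Y]\big)=v\lambda_i[Y_0]+v\lambda_i[Y_1]=0 .
\]
Thus $v|_Y\cap[Y]$ lies in $\calK\otimes\Q$, and so it vanishes in $\HH_l(M;\Q)$.

If $j>0$, then $\HH^{l-j}(Y_k)\cong\HH^{l-j}(Z)=0$ by the hypothesis on $j$. Therefore $b|_W$ is pulled back from $Y$, and $b|_W\cap[W]$ is the product of $v|_Y\cap[Y]$ with $[S^j]$. So in all cases the hypothesis of Proposition~\ref{prop: relation}(2) holds. We obtain
\[
b^2+p_{r/2}(\nu')z^2=0,
\]
where $\nu'$ is the normal bundle of the given embedding.

The rational Pontryagin classes of $\nu'$ are determined by the tangent bundle. Thus $p_{r/2}(\nu')$ vanishes on $X_s$, and agrees with $p_{r/2}(\nu)$ on $Y_0$. Evaluating the equation on these manifolds gives
\[
v^2[X_s]=0,\qquad v^2[Y_0]=-\tfrac14p[Y_0]=6\kappa .
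\]
Since $2v$ is integral, the restriction of $v$ to $Y_0$ lies in $B$. So $2v(g)$ is a non-zero divisor of $D$. Therefore the integral class $2v$ satisfies~\eqref{eq: product}, and it yields a solution in $\frac1D\Z$.
\end{proof}

\section{From manifolds with boundary to closed manifolds}\label{section: closed}
We cannot simply pass to the double of $M$, because its normal bundle has no nowhere vanishing section. The second condition in~\eqref{eq: nu} provides a substitute.

\begin{lemma}\label{lemma: closing}
Let $M$ be a compact connected manifold, and let $\zeta$ be a bundle of rank $q$ over $M$ such that the composite $M\to\BSO(q)\to\MSO(q)$ is null-homotopic. There is a closed connected manifold $\widehat M\supset M$ of the same dimension, with the following property. If $M$ embeds in $S^n$ with normal bundle $\zeta$, then $\widehat M$ embeds in $S^n$.
\end{lemma}
\begin{proof}
Let $E$ be the disk bundle of $\zeta$, with corners smoothed, and let $E^+$ be obtained from $E$ by attaching an external collar. The Thom map $E\to\MSO(q)$ is transverse to $\BSO(q)$, with preimage $M$. It is null-homotopic, because $E$ deformation retracts onto $M$. So it extends to a map on $E^+$ that sends $\partial E^+$ to the point at infinity.

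Make the extension transverse to $\BSO(q)$ without changing it on $E$. The preimage is a closed oriented submanifold of $E^+$ that contains $M$. Let $\widehat M$ be the component containing $M$. An embedding of $M$ with normal bundle $\zeta$ extends to an embedding of $E^+$.
\end{proof}

\begin{lemma}\label{lemma: dimensions}
Let $r\ge2$ be even, and let $m\ge\max(33,\,2r+6)$. There are an even integer $c\ge2$ with $c\neq r$, and an integer $j\ge0$, such that $m=2r+3c+j$ and $r+c-j\notin\{0,c,2c,2r\}$.
\end{lemma}
\begin{proof}
If $r=2$, take $c=4$. Then $r+c-j$ is negative. If $r\ge4$, the choice $c=2$ works unless $m$ is $3r+4$, $3r+6$ or $3r+8$. Since $m\ge33$, these cases occur only for $r\ge10$. In them take $c=4$, $4$ and $6$ respectively. Then $j\ge0$, and $r+c-j$ equals $12$, $10$ and $16$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: first main}]
Put $r=n-m-1$. The inequality $2n\le3m-4$ says that $m\ge2r+6$. Choose $c$ and $j$ as in Lemma~\ref{lemma: dimensions}, and put $l=r+c$. Then $m=2l+c+j$ and $n=3l+1+j$. Let $D$ be the constant of Section~\ref{section: odd}.

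Given a polynomial $P$, form the system $\calS$ of Lemma~\ref{lemma: systems}(1). By~\eqref{eq: nu}, Lemma~\ref{lemma: closing} applies to each $M\in\calM(\calS)$ with $\zeta=h^*\nu$. We obtain a finite list of closed connected $m$-manifolds $\widehat M\times S^j$, which can be computed from $P$.

Suppose that $P$ has an integer root. By Proposition~\ref{prop: odd}(1) and Lemma~\ref{lemma: closing}, some $\widehat M$ embeds in $\R^{3l+1}$. Since $\R^{3l+1}\times S^j$ embeds in $\R^n$, so does $\widehat M\times S^j$.

Conversely, suppose that some $\widehat M\times S^j$ embeds in $\R^n$. Then $M\times S^j$ embeds as well. By Proposition~\ref{prop: odd}(2), $\calS$ has a solution in $\frac1D\Z$, so $P$ has an integer root.

Thus an algorithm for the embedding problem would decide whether $P$ has an integer root.
\end{proof}

\section{Simplicial complexes}\label{section: complexes}
For complexes there are no Pontryagin classes to fix the scale. We replace the reference piece by a polyhedron that forces a linking number to be odd. The construction goes back to van Kampen and to Segal and Spie\.z~\cite{SS}. We include a proof of the form that we need.

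\begin{lemma}\label{lemma: gadget}
For $l\ge2$ there is a compact polyhedron $G\subset\R^{3l+1}$ of dimension $2l$, containing disjoint spheres $\Sigma^{2l}$ and $\Sigma^l$, with the following properties.
\begin{enumerate}
\item In every PL embedding of $G$ in $\R^{3l+1}$, the two spheres have odd linking number.
\item The sphere $\Sigma^l$ bounds a disk in $G$.
\item In the given embedding the linking number is $\pm1$, and $G$ has dimension $l+1$ near $\Sigma^l$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $d=3l+1$. Consider the $d+3$ vertices $o,a_1,\dots,a_{2l+2},b_1,\dots,b_{l+1}$. Let $F$ be the complex whose faces are the sets of at most $2l+1$ vertices not containing $o$, and the sets of at most $l+2$ vertices containing $o$. Of any two complementary sets, exactly one is a face.

Place the vertices in general position in $\R^d$, using the following Gale diagram in the plane. The vector $o$ has angle $0$, the $a_i$ have increasing angles close to $\pi/2$, and the $b_i$ have distinct angles slightly greater than $\pi$. The lengths are chosen so that the sum is zero. Each minimal Radon partition is obtained by drawing the line through one vector and dividing the other vectors according to their side.

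The line through $o$, or through some $b_i$, has all the $a_i$ on one side, and they do not form a face. The line through $a_i$ separates $\{o,a_1,\dots,a_{i-1}\}$ from the rest, and both sides are faces only for $i=l+2$. So the linear map $F\to\R^d$ has exactly one double point. It is a transverse intersection of the maximal face $\sigma=\{o,a_1,\dots,a_{l+1}\}$ with a $2l$-dimensional face.

Let $G$ be the image of $F$. Let $\Sigma^{2l}$ be the boundary of the simplex on the vertices not in $\sigma$. Let $\Sigma^l$ be a small sphere in $\sigma$ around the double point. Then (2) and (3) hold.

For a generic PL map $F\to\R^d$, count the intersection points of disjoint faces with $d+2$ vertices in total. Two disjoint faces with $d+1$ vertices in total can be enlarged to such a pair in exactly two ways, by the property of complementary sets. So, by van Kampen's argument, the parity of the count does not depend on the map. The linear map shows that it is odd.

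An embedding of $G$ restricts to an embedding of $F$ minus the open face $\sigma$. Extend it generically over $\sigma$. Modulo two, the count is then the linking number of $\partial\sigma$ with $\Sigma^{2l}$. Since $\partial\sigma$ is homologous to $\Sigma^l$ in $G\setminus\Sigma^{2l}$, this proves (1).
\end{proof}

\begin{proposition}\label{prop: complexes}
Let $l\ge2$. From a system $\calS$ one can compute a $2l$-dimensional complex $K$ with the following properties. If $\calS$ has an integer solution, then $K$ embeds piecewise linearly in $\R^{3l+1}$. If $K$ embeds piecewise linearly in $\R^{3l+1}$, then $\calS$ has a rational solution.
\end{proposition}
\begin{proof}
Suppose first that $l$ is even. Take $G$ and the manifolds $X_s$, with fixed triangulations. Let $W_s$ be the $l$-skeleton of $X_s$, and attach $W_s\times[0,1]$ to $X_s$ along $W_s\times\{0\}$. Join the $W_s\times\{1\}$ to $\Sigma^l$ by arcs. The union $L$ of $\Sigma^l$, the $W_s\times\{1\}$ and the arcs is homotopy equivalent to a wedge of $l$-spheres. Put $g=[\Sigma^l]$. Let $K$ be obtained by attaching $(l+1)$-cells along simplicial maps into $L$ that represent the relations of $\calS$.

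Suppose that $K$ is embedded, and let $u$ be the linking class of $\Sigma^{2l}$. By Alexander duality, $\HH^{2l}(S^{3l+1}\setminus\Sigma^{2l})=0$, so $u^2=0$. Also $u(g)$ is odd. The blocks, cylinders and new cells are disjoint from $\Sigma^{2l}$. So $u$ vanishes on the relations and satisfies~\eqref{eq: product}, and $\calS$ has a rational solution.

Conversely, suppose that $\calS$ has an integer solution, and define $v_s$ and $V_s$ as before. Start with the given embedding of $G$. Let $U$ be a small open regular neighborhood of $\Sigma^l$ in $\R^{3l+1}$, so that $G\cap U$ has dimension $l+1$. Embed the $V_s\times[-1,1]$ disjointly and piecewise linearly in $U\setminus G$, in such a way that $\theta\in\HH_l(V_s)$ goes to $v_s(\theta)g\in\HH_l(U)$. This embeds $X_s=\partial V_s\times\{0\}$ and $W_s\times[0,1]$. Embed the arcs in $U$, away from the $V_s\times\{0\}$.

The open set $O=U\setminus\bigcup X_s$ is $(l-1)$-connected. An element of $\pi_l(O)$ is determined by its image in $\HH_l(U)$ and by its linking numbers with the $X_s$. These invariants vanish for our attaching maps. The image vanishes because we have a solution, and the linking numbers vanish because $L$ misses each $V_s\times\{0\}$. So the new cells can be mapped into $O$. The part of $K$ that lies in $O$ has dimension $l+1$, and $2(l+1)<3l+1$. By general position we obtain an embedding of $K$.

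Now suppose that $l$ is odd. Take two disjoint copies of $G$, and let $g$ and $g'$ be the classes of their $l$-spheres. For every unknown $x$ of $\calS$, add two further $l$-spheres to $L$, with classes $[x]$ and $[x]'$. Impose the linear equations on the classes $[x]$ and $g$ by attaching cells.

If $A$ and $A'$ are integer combinations of these classes, then to \emph{impose $A'\parallel A$} means the following. Add a block $S^l\times S^l$, joined to $L$ as before, and attach cells that identify its two factors with $A$ and $2A'$. We impose
\[
[x]\parallel g,\qquad[x]'\parallel g',\qquad[x]+[x]'\parallel g+g'
\]
for every unknown $x$, and $[x_s]+[z_s]'\parallel g+[y_s]'$ for every $s$. This defines $K$.

Suppose that $K$ is embedded. Let $u$ and $u'$ be the linking classes of the two $2l$-spheres, and let $\Lambda=(u,u')$. By parts (1) and (2) of Lemma~\ref{lemma: gadget}, $\Lambda(g)$ and $\Lambda(g')$ are odd multiples of $(1,0)$ and $(0,1)$. By Alexander duality, $uu'=0$. Evaluating this on a block shows that $\Lambda(A')$ and $\Lambda(A)$ are linearly dependent.

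The first three conditions now give $\Lambda[x]=\bar x\Lambda(g)$ and $\Lambda[x]'=\bar x\Lambda(g')$, for a single rational number $\bar x$. The last condition gives $\bar z_s=\bar x_s\bar y_s$. So the numbers $\bar x$ solve $\calS$.

Conversely, let the $\bar x$ form an integer solution. Place the two copies of $G$ in disjoint balls. Let $U$ be a small regular neighborhood of their two $l$-spheres joined by an arc. Embed the spheres $[x]$ and $[x]'$ in $U$, in the classes $\bar xg$ and $\bar xg'$. For every imposed condition we then have $A'=tA$ in $\HH_l(U)$, with $t$ an integer. By Lemma~\ref{lemma: block}(2), the corresponding block can be embedded in $U$ as the boundary of a copy of $S^l\times D^{l+1}$, so that its factors represent $A$ and $2tA$. The argument is completed as in the even case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: complexes}]
Let $l=\lfloor(d-1)/3\rfloor\ge2$. By Lemma~\ref{lemma: systems}(2) and Proposition~\ref{prop: complexes}, from a polynomial $P$ we can compute a $2l$-complex that embeds in $\R^{3l+1}$ if and only if $P$ has a rational root.

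A complex of dimension less than $e$ embeds piecewise linearly in $\R^e$ if and only if its cone embeds piecewise linearly in $\R^{e+1}$. To see the ``if'' direction, pass to the link of the cone point. Taking $d-3l-1$ cones, we obtain a complex of dimension $d-l-1$ that embeds in $\R^d$ if and only if $P$ has a rational root. Finally, $2d\le3k+2$ implies that $d-l-1\le k$.
\end{proof}

\end{document}
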